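\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathrm B}
\newcommand{\NN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\mm}{\mathfrak m}
\newcommand{\mq}{\mathfrak m^{\square}}
\newcommand{\lc}{\lesssim}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Critical Bochner--Riesz means on quantum tori]{Weak type $(p,p)$ bounds for critical Bochner--Riesz means on quantum tori beyond the Stein--Tomas range}
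\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\ge3$ we prove that the Bochner--Riesz means of critical order $d(\frac1p-\frac12)-\frac12$ on the quantum torus $\T^d_\theta$ are uniformly of weak type $(p,p)$ when $1<p<\frac{2(10d+19)}{10d+39}$. This interval contains the Stein--Tomas exponent in its interior.
\end{abstract}

\maketitle

\section{Introduction and main result}

Summation of Fourier series is one of the basic problems of harmonic analysis on quantum tori. This paper is concerned with Bochner--Riesz summation at the critical order.

On the torus $\T^d$, the mean $\B^\delta_R$ is the Fourier multiplier with symbol $(1-|m/R|^2)_+^\delta$. The critical order for $L_p$ is
\[
\delta_p=d\Big|\frac1p-\frac12\Big|-\frac12
\]
whenever this number is positive. Uniform $L_p$ bounds fail at that order, and the expected substitute is the following.

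\begin{conj}
If $1\le p<\frac{2d}{d+1}$, then $\B_R^{\delta_p}$ is of weak type $(p,p)$, uniformly in $R>0$.
\end{conj}

M.~Christ \cite{Chr88,Chr87} proved this for $p$ below the Stein--Tomas exponent $\frac{2(d+1)}{d+3}$, and T.~Tao \cite{Tao96} reached that exponent. A.~Seeger \cite{See96} settled the planar case. Tao \cite{Tao98} later showed how to deduce such endpoint bounds from sharp bounds above the critical order, which S.~Lee \cite{Lee04} obtained for $p<\frac{2(d+2)}{d+4}$ by bilinear methods. The scalar theory has since gone much further. The non-endpoint conjecture in three dimensions is proved in the preprint \cite{OAI26}, and sharp restriction estimates in all dimensions have been announced (see \cite{Chu26} and the references there).

Scalar estimates do not pass to quantum tori by transference, which requires bounds with operator coefficients. Z.~Chen, Q.~Xu and Z.~Yin \cite{CXY13} proved $L_p$ summability on quantum tori for $\delta>(d-1)|\frac1p-\frac12|$, and X.~Lai \cite{Lai22} obtained the sharp non-endpoint result for $d=2$. Noncommutative restriction theorems of Stein--Tomas type appear in \cite{HLW23,SS26}. M.~de la Salle \cite{Del26} related radial Schur multipliers to the Kakeya problem. The work closest to ours is that of Lai \cite{Lai26}, who proved the case $p=1$ of the conjecture on quantum tori; see also \cite[Appendix A]{HWWX26}. We extend his theorem, for every $d\ge3$, to an interval of exponents which goes past the Stein--Tomas exponent.

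To state the result, fix a real skew-symmetric $d\times d$ matrix $\theta$. The quantum torus $\T^d_\theta$ is the von Neumann algebra generated by unitaries $U_1,\dots,U_d$ with $U_kU_j=e^{2\pi i\theta_{k,j}}U_jU_k$, equipped with the normal faithful tracial state $\tau$ that vanishes on $U^m=U_1^{m_1}\cdots U_d^{m_d}$ for $m\ne0$. Put $\|f\|_p=\tau(|f|^p)^{1/p}$, $\hat f(m)=\tau((U^m)^*f)$ and
\[
\B^\delta_Rf=\sum_{m\in\Z^d}\big(1-|m/R|^2\big)_+^\delta\,\hat f(m)U^m .
\]
Define $p_d$ by
\[
\frac1{p_d}-\frac12=\frac1{d+\frac{19}{10}},\qquad\text{that is,}\qquad p_d=\frac{2(10d+19)}{10d+39}.
\]

\begin{theorem}\label{t:main}
Let $d\ge3$ and $1<p<p_d$. For all $\theta$, all $f\in L_p(\T^d_\theta)$ and all $R,\lambda>0$,
\[
\lambda^p\,\tau\big(\chi_{(\lambda,\infty)}(|\B_R^{\delta_p}f|)\big)\le C_{d,p}\|f\|_p^p .
\]
\end{theorem}

\begin{theorem}\label{t:conv}
Let $d\ge3$, $1<p<\infty$ and $f\in L_p(\T^d_\theta)$.
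\begin{enumerate}[\rm (i)]
\item If $p<p_d$, then $\B^{\delta_p}_Rf\to f$ in $L_{p,\infty}(\T^d_\theta)$, and hence in measure, as $R\to\infty$.
\item If $|\frac1p-\frac12|\ge\frac{10}{10d+19}$ and $\delta>\delta_p$, then $\sup_R\|\B_R^\delta f\|_p\lc\|f\|_p$ and $\B_R^\delta f\to f$ in $L_p(\T_\theta^d)$.
\end{enumerate}
\end{theorem}

The Stein--Tomas exponent and Lee's exponent are obtained by writing $d+1$ and $d+2$, respectively, in place of $d+\frac{19}{10}$. For instance $p_3=\frac{98}{69}\approx1.420$, to be compared with $\frac43$ and $\frac{10}7\approx1.429$. We do not prove the full conjecture on quantum tori: the exponents $p_d\le p<\frac{2d}{d+1}$ are left open.

The proof uses no Calder\'on--Zygmund decomposition. We transfer the problem to finite matrices $A(x,y)$ indexed by points of $\R^d$ and supported where $|x-y|$ is very close to $1$. The part of $A$ carrying its large singular values can be written both as $PA$ and as $AQ$, with projections $P$ and $Q$. Inserting both expressions in Tomas's $TT^*$ argument produces a sum over two rows $x,x'$ and two columns $y,y'$. When $x'$ and $y$ are frozen, $x$ and $y'$ range over two unit spheres, and the sum is controlled by a Radon transform between these spheres. This is a matrix counterpart of Wolff's hairbrush argument \cite{Wol95}, with $y$ as the stem.

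The Radon transform has a fold singularity, which causes a loss unless the matrix is confined to a small block. We therefore apply the estimate twice. The first application is to small blocks, where the fold is harmless. The second reassembles the blocks, after a truncation that controls blocks of many shapes at once.

\subsection*{Outline of the paper}
Section \ref{s:pre} collects facts about matrices and Schur multipliers. In Section \ref{s:trans} we reduce both theorems to an estimate at a single scale. Section \ref{s:single} derives that estimate from a bound for the four-point sum just described. The bound is proved in Section \ref{s:form}, and the required estimate for the Radon transform in Section \ref{s:radon}.

\subsection*{Notation}
Throughout, $d\ge3$ and $n=d-1$. We write $A\lc B$ for $A\le CB$, and $A\approx B$ for a two-sided bound. Constants may depend on $d$, on exponents and on fixed cutoff functions, but never on the size of a matrix. The side length of a dyadic cube $I$ is $\ell(I)$. We fix a power of two $\ell_0$, sufficiently small in terms of $d$. Apart from the radius in $\B_R^\delta$, the scale parameters $R,T,V,\alpha,\beta$ are powers of two unless stated otherwise.

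\section{Preliminaries on matrices and Schur multipliers}\label{s:pre}

\subsection{Singular values}
By a \emph{matrix} we mean a complex matrix $A=(A(x,y))$ whose rows $x$ and columns $y$ run through finite subsets of $\R^d$. Its restriction to $X\times Y$ is $A_{X,Y}$, its operator norm is $\|A\|$, and its Schatten norms are $\|A\|_p$. For a function $h(x,y)$, the entrywise product is $h\circ A$. With $s_1(A)\ge s_2(A)\ge\cdots$ the singular values, put
\[
\NN(A,\sigma)=\#\{k:s_k(A)>\sigma\},\qquad D(A,\sigma)=\min_{\|A'\|\le\sigma}\|A-A'\|_2 .
\]
The minimum is attained by replacing each $s_k(A)$ by $\min(s_k(A),\sigma)$, which amounts to multiplying $A$ on the left by a contraction. Hence
\begin{equation}\label{e:D}
D(A,\sigma)^2=\sum_k(s_k(A)-\sigma)_+^2\ge\sigma^2\NN(A,2\sigma).
\end{equation}
Both $\NN$ and $D$ are subadditive in the pair $(A,\sigma)$. We shall also use the following evident inequality. If $X'$ is the set of nonzero rows of $A_{X,Y}$, then for any numbers $w(x)$,
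\begin{equation}\label{e:block}
\sum_{y\in Y}\Big|\sum_{x\in X}w(x)A(x,y)\Big|^2\le\|A_{X,Y}\|^2\sum_{x\in X'}|w(x)|^2 .
\end{equation}

\subsection{Thin matrices and flat rectangles}
Set $\rho(x,y)=|x-y|^2-1$. Then
\begin{equation}\label{e:four}
\rho(x,y)-\rho(x,y_0)-\rho(x_0,y)+\rho(x_0,y_0)=-2(x-x_0)\cdot(y-y_0).
\end{equation}

\begin{definition}
A matrix $A$ is \emph{$R$-thin}, for $R\ge1$, if $A(x,y)=0$ whenever $|\rho(x,y)|>4/R$. It is \emph{local} if its rows lie in one dyadic cube and its columns lie in one dyadic cube, both of side at most $\ell_0$.

For real $T>0$, a set $X\times Y$ is \emph{$T$-flat} if $|(x-x')\cdot(y-y')|\le1/T$ for all $x,x'\in X$ and $y,y'\in Y$. We put
\[
\mm_T(A)=\sup_{X\times Y\ T\text{-flat}}\|A_{X,Y}\|^2,\qquad
\mq_T(A)=\sup_{\ell(I)\ell(J)\le1/T}\|A_{I,J}\|^2,
\]
where $I$ and $J$ are dyadic cubes.
\end{definition}

\begin{lemma}\label{l:schur}
Let $K\ge1$ and let $X\times Y$ be $(T/K)$-flat. Then
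\[
\|e^{i\zeta T\rho}\circ A_{X,Y}\|\le C_K(1+|\zeta|)^{2d+1}\|A_{X,Y}\|,\qquad\zeta\in\R .
\]
In particular, for a Schwartz function $h$, multiplication by $h(T\rho)$ increases $\mm_T$ and $\mq_T$ by at most a constant factor.
\end{lemma}

\begin{proof}
We may take $X$ finite. Fix $x_0\in X$ and $y_0\in Y$. Among the vectors of $X-x_0$ choose a basis of their span with maximal volume. By Cramer's rule,
\[
T(x-x_0)\cdot(y-y_0)=f(x)\cdot g(y),\qquad f(x)\in[-1,1]^d,\quad g(y)\in[-K,K]^d .
\]
Multiply $(f,g)\mapsto e^{-2i\zeta f\cdot g}$ by a smooth cutoff and expand in a Fourier series. The absolute values of the coefficients have sum $O((1+|\zeta|)^{2d+1})$. By \eqref{e:four}, each term contributes a unimodular function of $x$ times a unimodular function of $y$, which preserves the operator norm. The last assertion follows by Fourier inversion.
\end{proof}

\begin{lemma}\label{l:growth}
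Let $A$ be local and $R$-thin. For every real $0<T\le R$,
\[
\mm_T(A)\lc(R/T)^n\mm_R(A),\qquad\mq_T(A)\lc(R/T)^n\mq_R(A).
\]
Consequently $\mq_R(A)\lc\mm_R(A)$ and $\|A\|^2\lc R^n\mq_R(A)$.
\end{lemma}

\begin{proof}
Let $X\times Y$ be a $T$-flat set of rows and columns. The symmetric convex body
\[
K=\{z:|z|\le\max(1,T),\ |(x-x')\cdot z|\le1\text{ for all }x,x'\in X\}
\]
contains the unit ball, and $Y-Y\subset T^{-1}K$. John's theorem gives a centered parallelepiped $K_0$ with $K_0\subset K\subset CK_0$. Tile $\R^d$ by translates of $(2R)^{-1}K_0$. The product of $X$ with any tile is $R$-flat, and $Y$ lies in a box with $O(R/T)$ tiles along each edge.

The unit sphere about $x$ meets $O((R/T)^n)$ tiles of such a box, since it is the boundary of a convex set. The same holds for its $4/R$-neighborhood, because each tile contains a ball of radius $\gtrsim1/R$. Applying \eqref{e:block} to each tile and summing gives the first inequality.

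For the second, consider $I\times J$ with $1/R<\ell(I)\ell(J)\le1/T$; we may assume $\ell(I)\le\ell_0$. Argue in the same way, with the dyadic subcubes of $J$ of side $1/(R\ell(I))$ as tiles. Finally, $\mq_R\le\mm_{R/d}$ and $\|A\|^2=\mq_1(A)$.
\end{proof}

\subsection{Simultaneous truncation}
Let $X_0,Y_0$ be dyadic cubes of side $\ell_0$ and let $T\ge\ell_0^{-2}$. For each of the $O(\log T)$ numbers $\alpha\in[(T\ell_0)^{-1},\ell_0]$, let $\mathcal R_\alpha$ be the partition of $X_0\times Y_0$ into dyadic products $I\times J$ with $\ell(I)=\alpha$ and $\ell(J)=(T\alpha)^{-1}$.

\begin{lemma}\label{l:trunc}
Let $A$ be a $2T$-thin matrix on $X_0\times Y_0$ and let $\sigma>0$. There is a $T$-thin matrix $A'$ with the same rows and columns such that
\[
\mq_T(A')\lc\sigma^2,\qquad
\|A-A'\|_2\le\sum_\alpha\Big(\sum_{I\times J\in\mathcal R_\alpha}D(A_{I,J},\sigma)^2\Big)^{1/2}.
\]
\end{lemma}

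\begin{proof}
Let $\mathcal C_\alpha$ be the convex set of matrices all of whose $\mathcal R_\alpha$-blocks have norm at most $\sigma$. Let $\Pi_\alpha$ be the nearest point map onto $\mathcal C_\alpha$ for $\|\cdot\|_2$. It is $1$-Lipschitz, and it multiplies each $\mathcal R_\alpha$-block on the left by a contraction.

Suppose $\alpha<\alpha'$ and $I'\times J'\in\mathcal R_{\alpha'}$. Then $I'$ is a union of cubes of side $\alpha$, while $J'$ lies in a single cube of side $(T\alpha)^{-1}$. So $\Pi_\alpha$ multiplies the block $I'\times J'$ on the left by a block diagonal contraction. Thus $\Pi_\alpha\mathcal C_{\alpha'}\subset\mathcal C_{\alpha'}$.

Apply all the $\Pi_\alpha$ to $A$ in decreasing order of $\alpha$. The result $A''$ lies in every $\mathcal C_\alpha$, so $\mq_T(A'')\le\sigma^2$. Since
\[
\|\Pi_\alpha F-A\|_2\le\|F-A\|_2+\|\Pi_\alpha A-A\|_2
\]
for every $F$, we have $\|A''-A\|_2\le\sum_\alpha\|\Pi_\alpha A-A\|_2$.

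Now put $A'=h(T\rho)\circ A''$, where $0\le h\le1$ is smooth, equals $1$ on $[-2,2]$ and is supported in $[-4,4]$. Then $A-A'=h(T\rho)\circ(A-A'')$, and Lemma \ref{l:schur} bounds $\mq_T(A')$.
\end{proof}

\section{Transference and reduction to a single scale}\label{s:trans}

\subsection{From quantum tori to matrices}
Write $m_\delta(x,y)=(1-|x-y|^2)_+^\delta$. Our main results follow from the next theorem.

\begin{theorem}\label{t:matrix}
Let $1<p<p_d$. For every matrix $F$ and every $\lambda>0$,
\[
\lambda^p\NN(m_{\delta_p}\circ F,\lambda)\le C_{d,p}\|F\|_p^p .
\]
\end{theorem}

The passage from Schur multipliers to Fourier multipliers is the usual F{\o}lner set argument, as in \cite{NR11}.

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $f$ be a polynomial, that is, a finite linear combination of the $U^m$. Put $\Gamma_L=[-L,L]^d\cap\Z^d$ and
\[
f_L(x,y)=\tau((U^x)^*fU^y),\qquad x,y\in\Gamma_L .
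\]
This is a compression of left multiplication by $f$, so $\|f_L\|\le\|f\|_\infty$. The entry $f_L(x,y)$ is $\hat f(x-y)$ times a unimodular number independent of $f$. Therefore
\[
(\B_R^\delta f)_L(x,y)=m_\delta(x/R,y/R)f_L(x,y).
\]
The diagonal entry of $(f_L^*f_L)^k$ at $x$ equals $\tau((f^*f)^k)$ unless $x$ is within distance $O_{k,f}(1)$ of the boundary of $\Gamma_L$. Hence the normalized distribution of the singular values of $f_L$ converges weakly to the spectral distribution of $|f|$. The same is true for $g=\B_R^{\delta_p}f$. Theorem \ref{t:matrix}, for the point set $R^{-1}\Gamma_L$, gives
\[
\lambda^p\tau(\chi_{(\lambda,\infty)}(|g|))\le\liminf_{L\to\infty}\frac{\lambda^p\NN(g_L,\lambda)}{\#\Gamma_L}\lc\lim_{L\to\infty}\frac{\|f_L\|_p^p}{\#\Gamma_L}=\|f\|_p^p .
\]
Polynomials are dense in $L_p$, and for fixed $R$ the map $\B_R^{\delta_p}$ is continuous from $L_p$ to $L_\infty$. So the estimate extends to all of $L_p$.
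\end{proof}

\begin{proof}[Proof of Theorem \ref{t:conv}]
Convergence is clear for polynomials, so both convergence statements follow from uniform bounds. It remains to prove the bound in (ii), and by duality we may assume $p\le p_d$. If $\delta_p<\delta<n/2$, then $\delta=\delta_{p_1}$ for some $1<p_1<p$. Real interpolation (see \cite{PX03}) between Theorem \ref{t:main} at $p_1$ and the $L_2$ bound gives the claim. Means of larger order are averages over $R$ of means of smaller order.
\end{proof}

\subsection{Summation over scales}
Let $q_d=2+\frac{40}{10d-1}$ be the exponent conjugate to $p_d$. The next estimate is proved in Section \ref{s:single}.

\begin{theorem}\label{t:single}
Let $q>q_d$ and let $A$ be $R$-thin with $\mm_R(A)\le1$. Then $\|A\|\lc R^{n/2}$ and
\[
\NN(A,\lambda R^{n/2})\lc\lambda^{-q}R^{-d}\|A\|_2^2,\qquad\lambda>0 .
\]
\end{theorem}

Since the right side involves the Hilbert--Schmidt norm, different scales can be added by orthogonality. The way in which this yields a weak type bound is familiar from the scalar theory; compare \cite{See96,HNS11}.

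\begin{proof}[Proof of Theorem \ref{t:matrix}]
Put $q=p'$, so that $\delta=\delta_p=\frac n2-\frac dq$, and fix $q_1\in(q_d,q)$. Write
\[
m_\delta=\sum_{j\ge0}2^{-j\delta}h(2^j\rho),\qquad h\in C_c^\infty((-2,-\tfrac12)).
\]
Let $W$ be a matrix with $\|W\|\le1$ and rank at most $k$. We claim that
\begin{equation}\label{e:restricted}
\|m_\delta\circ W\|_q\lc k^{1/q}.
\end{equation}
The matrix $A_j=h(2^j\rho)\circ W$ is $2^j$-thin, and $\mm_{2^j}(A_j)\lc1$ by Lemma \ref{l:schur}. Also $\sum_j\|A_j\|_2^2\lc\|W\|_2^2\le k$. For dyadic $\lambda$, let $Z_{j,\lambda}$ be the part of $2^{-jn/2}A_j$ with singular values in $(\lambda,2\lambda]$, and let $k_{j,\lambda}$ be its rank. By Theorem \ref{t:single}, only $\lambda\lc1$ occur, and
\[
\sum_j2^{jd}k_{j,\lambda}\lc\lambda^{-q_1}k .
\]
We have $m_\delta\circ W=\sum_\lambda Z_\lambda$, where $Z_\lambda=\sum_j2^{jd/q}Z_{j,\lambda}$. For $i\in\Z$, the sum of the terms with $j\le i$ has norm at most $C\lambda2^{id/q}$. Hence $\NN(Z_\lambda,C\lambda2^{id/q})\le\sum_{j>i}k_{j,\lambda}$, and
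\[
\|Z_\lambda\|_q^q\lc\lambda^q\sum_{i\in\Z}2^{id}\sum_{j>i}k_{j,\lambda}\lc\lambda^{q-q_1}k .
\]
Summing the norms over $\lambda\lc1$ proves \eqref{e:restricted}.

Now let $W$ be the partial isometry associated with the $k$ largest singular values of $m_\delta\circ F$. Then
\[
k\,s_k(m_\delta\circ F)\le\operatorname{tr}\big(W^*(m_\delta\circ F)\big)=\operatorname{tr}\big((m_\delta\circ W)^*F\big)\lc k^{1/q}\|F\|_p .
\]
Thus $s_k(m_\delta\circ F)\lc k^{-1/p}\|F\|_p$ for every $k$, as required.
\end{proof}

\section{Proof of the single scale estimate: Theorem \ref{t:single}}\label{s:single}

\subsection{A four-point form}
Call a function $k$ on $\R$ \emph{admissible} if
\[
k(z)=\int\chi(\zeta)e^{i\zeta z}\,d\zeta,
\]
with $\chi$ smooth and supported in a fixed compact subset of $\R\setminus\{0\}$. Bounds involving $k$ depend on this set and, linearly, on a $C^M$ norm of $\chi$, where $M=M(d)$.

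In this subsection the rows and columns of $A$ lie in dyadic cubes $X_0$ and $Y_0$, of sides $\alpha_0,\beta_0\le\ell_0$, and we put $\mu_0=\alpha_0\beta_0$. Let $P$ and $Q$ be square matrices indexed by the rows and by the columns of $A$, respectively. Define
\begin{equation}\label{e:S}
\cS=\sum_{x,x',y,y'}k(T\rho(x,y'))\,P(x',x)A(x,y)\,Q(y,y')\overline{A(x',y')} .
\end{equation}
The following proposition is the main estimate of the paper. Its proof is given in Section \ref{s:form}.

\begin{proposition}\label{p:form}
If $k$ is admissible, $A$ is $T$-thin and $T\mu_0\ge1$, then
\begin{multline*}
|\cS|\lc(T\mu_0)^{\frac{n-1}2}\log^2(2T\mu_0)\,\|P\|_2\|Q\|_2\\
\times\min\big\{(1+T\mu_0^5)^{1/6}\mm_T(A),\ T^{1/4}\mq_T(A)\big\}.
\end{multline*}
\end{proposition}

\begin{lemma}\label{l:step}
Let $A$ be $R$-thin, $V\ge1$ and $0<\eps<\frac14$.
\begin{enumerate}[\rm (i)]
\item If $\sigma^2\gtrsim\mm_R(A)(R\mu_0)^nV^{-\frac d2+\eps}(1+V\mu_0^4)^{1/6}$, then
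\[
D(A,\sigma)^2\lc\frac V{R\mu_0}\|A\|_2^2 .
\]
\item If $\alpha_0=\beta_0=\ell_0$ and $\sigma^2\gtrsim\mq_R(A)R^nV^{-\frac d2+\frac14+\eps}$, then
\[
D(A,\sigma)^2\lc\frac VR\|A\|_2^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $T_0=V/\mu_0$. In both cases we must show $R\,D(A,\sigma)^2\lc T_0\|A\|_2^2$, so we may assume $T_0<R$. Let $P=\chi_{(\sigma,\infty)}(|A^*|)$, $Q=\chi_{(\sigma,\infty)}(|A|)$ and $E=PA=AQ$. Then
\[
D(A,\sigma)^2\le\|E\|_2^2=\operatorname{tr}(A^*E),\qquad\|P\|_2^2=\|Q\|_2^2\le\sigma^{-2}\|E\|_2^2 .
\]
Choose $\psi(z)=\int\chi_0(\zeta)e^{i\zeta z}d\zeta$, with $\chi_0\in C_c^\infty((-1,1))$, such that $\psi\ge0$ on $\R$ and $\psi\ge1$ on $[-4,4]$. Since $A$ is $R$-thin, the Cauchy--Schwarz inequality gives
\[
\|E\|_2^4\le\|A\|_2^2\sum_{x,y'}\psi(R\rho(x,y'))|E(x,y')|^2 .
\]
A dyadic partition of unity in $\zeta$ yields
\[
R\psi(Rz)=\int\chi_0(\zeta/R)e^{i\zeta z}d\zeta=O(T_0)+\sum_{T_0<T\le R}Tk_T(Tz),
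\]
with uniformly admissible $k_T$. Since $|E(x,y')|^2=(AQ)(x,y')\overline{(PA)(x,y')}$, the sum $\sum k_T(T\rho)|E|^2$ is exactly the form \eqref{e:S}. Proposition \ref{p:form} and Lemma \ref{l:growth} therefore give
\[
R\|E\|_2^2\lc\|A\|_2^2\Big(T_0+\sigma^{-2}\sum_{T\ge T_0}T(T\mu_0)^{\frac{n-1}2+\eps}(R/T)^n\Theta(T)\Big).
\]
Here $\Theta(T)$ may be either $(1+T\mu_0^5)^{1/6}\mm_R(A)$ or $T^{1/4}\mq_R(A)$. As $n\ge2$, the terms decrease geometrically. Their sum is thus
\[
\lc T_0(R\mu_0)^nV^{-\frac d2+\eps}\Theta(T_0)\lc T_0\sigma^2 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{t:single}}
Cut the rows and columns by dyadic cubes of side $\ell_0$. Since $|x-y|\le3$ on the support of $A$, this writes $A$ as a sum of $O(1)$ direct sums of local blocks. So we may assume that $A$ is local, with $\alpha_0=\beta_0=\ell_0$. Lemma \ref{l:growth} then gives $\|A\|\lc R^{n/2}$.

Fix a small $\eps>0$ and put $\gamma=\frac d2-\frac1{20}-\eps$. For $T\ge\ell_0^{-2}$ let $\sigma^2=R^nT^{-5\gamma}$. We claim that
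\begin{equation}\label{e:claim}
D(A,C\sigma\log T)^2\lc(\log T)^4\,\frac{T^5}R\|A\|_2^2 .
\end{equation}
This is trivial if $T^5>R$, so assume $T^5\le R$.

For $1\le V\le T$ put
\[
\sigma_V^2=(R/T)^n(T^5/V)^{-\frac d2+\eps}(T/V)^{1/6}.
\]
Apply Lemma \ref{l:step}(i) to each block $A_{I,J}$ with $I\times J\in\mathcal R_\alpha$. Here $\mu_0=1/T$, and we use $T^5/V$ in place of $V$. Summing over the blocks, we get
\[
\sum_{I\times J\in\mathcal R_\alpha}D(A_{I,J},\sigma_V)^2\lc\frac{T^6}{VR}\|A\|_2^2 .
\]
Lemma \ref{l:trunc} now provides $T$-thin matrices $A^{(V)}$ with
\begin{equation}\label{e:AV}
\mq_T(A^{(V)})\lc\sigma_V^2,\qquad\|A-A^{(V)}\|_2^2\lc(\log T)^2\frac{T^6}{VR}\|A\|_2^2 .
\end{equation}
Decompose
\[
A=A^{(1)}+\sum_{1\le V<T}Z_V+(A-A^{(T)}),\qquad Z_V=A^{(2V)}-A^{(V)} .
\]
The parameters were chosen so that, for $1\le V\le T$,
\begin{equation}\label{e:balance}
\sigma_V^2\,T^nV^{-\frac d2+\frac14+\eps}=R^nT^{-\frac{5d}2+5\eps}(T/V)^{1/6}V^{1/4}\le\sigma^2 .
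\end{equation}
By Lemma \ref{l:growth} and \eqref{e:balance}, $\|A^{(1)}\|\lc\sigma$. Next, $Z_V$ is $T$-thin and $\mq_T(Z_V)\lc\sigma_V^2$. By \eqref{e:balance}, Lemma \ref{l:step}(ii) applies with $T$ in place of $R$, and together with \eqref{e:AV} it gives
\[
D(Z_V,\sigma)^2\lc\frac VT\|Z_V\|_2^2\lc(\log T)^2\frac{T^5}R\|A\|_2^2 .
\]
By \eqref{e:AV}, $\|A-A^{(T)}\|_2^2$ obeys the same bound. The subadditivity of $D$ now proves \eqref{e:claim}.

From \eqref{e:D} and \eqref{e:claim} we obtain
\[
\NN\big(A,2CR^{n/2}T^{-5\gamma/2}\log T\big)\lc(\log T)^2\big(T^{5\gamma/2}\big)^{2+2/\gamma}R^{-d}\|A\|_2^2 .
\]
Only $\lambda\lc1$ needs to be considered. Take the least $T\ge\ell_0^{-2}$ with $2CT^{-5\gamma/2}\log T\le\lambda$. Since $2+2/\gamma\to q_d$ as $\eps\to0$, the right side is $\lc\lambda^{-q}R^{-d}\|A\|_2^2$ when $\eps$ is small enough. \qed

\section{Proof of the estimate for the four-point form}\label{s:form}

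\subsection{Proof of Proposition \ref{p:form}: Setup}
In \eqref{e:S} put
\[
a=x-x',\quad b=y-y',\quad v=x'-y,\quad c=\rho(x',y)=|v|^2-1,
\]
and $\rho_1=T\rho(x,y)$, $\rho_2=T\rho(x',y')$. Thus $x-y=v+a$ and $x'-y'=v+b$. In every nonzero term we have $|\rho_1|,|\rho_2|\le4$, and by \eqref{e:four},
\begin{equation}\label{e:phase}
T\rho(x,y')=T(2a\cdot b-c)+\rho_1+\rho_2 .
\end{equation}

Split $P$ into pieces supported on $\alpha/2<|a|\le\alpha$, where $(T\beta_0)^{-1}\le\alpha\lc\alpha_0$. For the smallest $\alpha$ we include all $|a|\le\alpha$. Split $Q$ in the same way according to $|b|$, with $(T\alpha_0)^{-1}\le\beta\lc\beta_0$. There are $O(\log^2(2T\mu_0))$ pairs $(\alpha,\beta)$, so it suffices to treat one pair with no logarithmic factor. We keep the names $P,Q$ for the pieces and set
\[
\mu=\alpha\beta,\qquad N=T\mu .
\]
The substitution $(x,x',y,y')\mapsto(-y',-y,-x',-x)$ exchanges $a$ and $b$ and fixes $v$. Hence each statement below about rows has a counterpart about columns.

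\begin{lemma}\label{l:count}
Let $L\ge1$ and let $\varsigma$ be dyadic with $(T\alpha)^{-1}\le\varsigma\lc\beta_0$. Suppose $P(x',x)\ne0$. Then the columns $y$ with $A(x,y)\ne0$ and $|\rho(x',y)|\le L\alpha\varsigma$ lie in $O(L(\beta_0/\varsigma)^{n-1})$ dyadic cubes of side $\varsigma$.
\end{lemma}

\begin{proof}
If $\alpha$ takes its smallest value, then $\varsigma\ge\beta_0$ and one cube suffices. Otherwise $|a|>\alpha/2$. Let $\Pi$ be the hyperplane bisecting $x$ and $x'$. Then
\[
2|a|\operatorname{dist}(y,\Pi)=|\rho(x',y)-\rho(x,y)|\le5L\alpha\varsigma .
\]
Moreover $y$ is within $4\varsigma$ of the unit sphere about $x$, and $\Pi$ passes close to the center of this sphere. So $y$ is within $O(\varsigma)$ of a zone of width $O(L\varsigma)$ around an $(n-1)$-sphere of radius $\approx1$. Since also $y\in Y_0$, the bound follows.
\end{proof}

Fix a large constant $N_0=N_0(d)$. We call a pair $(x',y)$ \emph{resonant} if $N>N_0$ and $|c|\le16\mu$.

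\subsection{Estimate of the nonresonant part}
For dyadic $L\ge1$, consider the nonresonant pairs with $L\le1+T|c|<2L$. For these, $N\lc L$. By \eqref{e:phase}, the kernel equals
\[
k\big(2N\tilde a\cdot\tilde b-Tc+\rho_1+\rho_2\big),\qquad\tilde a=a/\alpha,\quad\tilde b=b/\beta .
\]
Regard it as a function of $(\tilde a,\tilde b,\rho_1,\rho_2)$ on the set $|\tilde a|,|\tilde b|\le2$, $|\rho_1|,|\rho_2|\le5$. There $|2N\tilde a\cdot\tilde b|\le\max(8N_0,T|c|/2)$. Hence every derivative of this function is $O(L^{-M})$, for each $M$.

Insert a cutoff and expand in a Fourier series. The exponentials in $\tilde a$ and $\tilde b$ can be absorbed in $P$ and $Q$ without changing their Hilbert--Schmidt norms. Those in $\rho_1,\rho_2$ replace the two copies of $A$ by matrices $A_1,A_2$ of the form $e^{i\zeta T\rho}\circ A$. By Lemma \ref{l:schur}, this costs a polynomial factor in the frequency, which the decay of the coefficients absorbs. So it is enough to estimate
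\[
L^{-M}\sum_{x',y}\Big|\sum_xP(x',x)A_1(x,y)\Big|\,\Big|\sum_{y'}Q(y,y')\overline{A_2(x',y')}\Big|,
\]
where $(x',y)$ runs over the pairs under consideration.

For fixed $x'$, the rows $x$ lie in $O(1)$ dyadic cubes of side $\alpha$. Group the columns into cubes of side $(T\alpha)^{-1}$. By \eqref{e:block} and Lemma \ref{l:count},
\[
\sum_{x',y}\Big|\sum_xP(x',x)A_1(x,y)\Big|^2\lc L(T\alpha\beta_0)^{n-1}\mq_T(A_1)\|P\|_2^2 .
\]
The other factor satisfies the symmetric bound, and $(T\alpha\beta_0)(T\beta\alpha_0)=NT\mu_0\lc LT\mu_0$. Use the Cauchy--Schwarz inequality and sum in $L$. The nonresonant pairs contribute
\[
\lc(T\mu_0)^{\frac{n-1}2}\mq_T(A)\|P\|_2\|Q\|_2 .
\]
This is acceptable, since $\mq_T(A)\lc\mm_T(A)$.

\subsection{Estimate of the resonant part}
Now $N>N_0$, so neither $\alpha$ nor $\beta$ takes its smallest value. Given $v$, put
\[
\Sigma=\{a:|v+a|=1\},\qquad\Sigma^\alpha=\{a\in\Sigma:\alpha/4\le|a|\le2\alpha\},
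\]
with surface measure. The next result is proved in Section \ref{s:radon}.

\begin{proposition}\label{p:radon}
Let $k$ be admissible, $\alpha,\beta\lc\ell_0$, $N\ge1$ and $|c|\le16\mu$. The operator $\mathcal K:L_2(\Sigma^\beta)\to L_2(\Sigma^\alpha)$ with kernel $k(T(2a\cdot b-c))$ satisfies
\[
\|\mathcal K\|\lc T^{-n/2}(1+N\mu)^{-1/3}.
\]
If $|c|\ge C_1\mu^2$, where $C_1\ge1$ is an absolute power of two, then
\[
\|\mathcal K\|\lc T^{-n/2}(1+T|c|)^{-1/2}.
\]
\end{proposition}

Let $\eta_*=\max(C_1\mu,1/N)\le1$. Divide the resonant pairs into classes indexed by the dyadic numbers $\eta\in[\eta_*,16]$. The class $\eta_*$ is defined by $|c|\le\eta_*\mu$, and the others by $\eta\mu/2<|c|\le\eta\mu$. In the class $\eta$, Proposition \ref{p:radon} gives $\|\mathcal K\|\lc T^{-n/2}\varkappa_\eta$, where
\[
\varkappa_{\eta_*}=(N\eta_*)^{-1/3},\qquad\varkappa_\eta=(N\eta)^{-1/2}\quad(\eta>\eta_*).
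\]
We claim that the contribution $\cS_\eta$ of this class satisfies
\begin{equation}\label{e:Seta}
|\cS_\eta|\lc(T\mu_0)^{\frac{n-1}2}N^{1/2}\varkappa_\eta\min\{\eta\,\mm_T(A),\mq_T(A)\}\|P\|_2\|Q\|_2 .
\end{equation}
This finishes the proof of Proposition \ref{p:form}. Indeed,
\[
\sum_\eta N^{1/2}\varkappa_\eta\,\eta\lc1+N^{1/6}\eta_*^{2/3}\lc1+(T\mu^5)^{1/6}.
\]
Also $\eta_*^2\ge\mu/N=1/T$ and $\eta_*\ge\mu^{3/4}N^{-1/4}$, so that
\[
\sum_\eta N^{1/2}\varkappa_\eta\lc\eta_*^{-1/2}+N^{1/6}\eta_*^{-1/3}\lc T^{1/4}.
\]

We prove \eqref{e:Seta} in three steps, using repeatedly that $\eta\ge\mu$ and $N\eta\ge1$.

\medskip\noindent\emph{Step 1. Cells.}
Fix a row $x'$ and a dyadic cube $J$ of side $\beta$. Call a column $y\in J$ \emph{relevant} if $(x',y)$ is in the class $\eta$, and suppose that there is such a column. We shall group the rows into cells that do not depend on which relevant $y$ is chosen.

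Let $e$ be the unit vector pointing from the center of $J$ to $x'$. Write $z=\bar z+z_ee$ with $\bar z\perp e$. For relevant $y$ we have $|v|=1+O(\eta\mu)$, and therefore
\begin{equation}\label{e:v}
|\bar v|\lc\beta,\qquad|v_e-1|\lc\beta(\beta+\alpha\eta).
\end{equation}
The same bounds hold for $v+b$ when $b\in\Sigma^\beta$. Hence
\begin{equation}\label{e:b}
|b_e|\lc\beta(\beta+\alpha\eta),\qquad b\in\Sigma^\beta .
\end{equation}

On the set $\Omega=\{a:\alpha/4\le|\bar a|\le\alpha,\ |a_e|\le|\bar a|\}$ consider the functions
\[
t=|\bar a|,\quad\omega=\frac{\bar a}t,\quad u=\frac{a_e}t,\quad H=\frac{|a|^2+2a_e}t=t(1+u^2)+2u .
\]
Divide $[\alpha/4,\alpha]$ into $N\eta$ equal intervals. Divide the unit sphere of $e^\perp$ into sets of diameter $O(1/N)$ and measure $\approx N^{1-n}$. A product of two such pieces is called a \emph{base}.

Take two points of $\Omega$ whose coordinates $(t,\omega)$ lie in the same base, and let $\Delta$ denote the difference of values at these points. The formula for $H$ gives
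\begin{equation}\label{e:du}
|\Delta u|\lc|\Delta t|+|\Delta H|\lc\frac\alpha{N\eta}+|\Delta H| .
\end{equation}
For relevant $y$ we have the identity
\[
\frac{|v+a|^2-1}t=H+2\bar v\cdot\omega+2(v_e-1)u+\frac ct .
\]
The second and fourth terms on the right vary by $O(\beta/N)$. For the third, use \eqref{e:v}, \eqref{e:du} and $\alpha(\beta+\alpha\eta)\lc\eta$. Since $\ell_0$ is small, we obtain
\begin{equation}\label{e:dH}
\Big|\Delta\Big(\frac{|v+a|^2-1}t\Big)-\Delta H\Big|\le\frac{C\beta}N+\frac12|\Delta H| .
\end{equation}

Call a row $x$ \emph{retained} if $P(x',x)\ne0$ and $A(x,y)\ne0$ for some relevant $y$. For such a row, the relation $2v\cdot a=\rho(x,y)-c-|a|^2$ gives $|a_e|\lc\alpha(\alpha+\beta)$, so $a\in\Omega$. Partition the retained rows into \emph{cells}, according to the base containing $(t,\omega)$ and the interval containing $H$ in a grid of mesh $\beta/N$.

A cell $X$ is \emph{active} for a relevant $y$ if $A(x,y)\ne0$ for some $x\in X$. At such a point $|\rho(x,y)|/t\lc(T\alpha)^{-1}=\beta/N$. Hence \eqref{e:du} and \eqref{e:dH} have the following consequences.
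\begin{enumerate}[\rm (a)]
\item For each relevant $y$, only $O(1)$ cells with a given base are active.
\item Let $X$ be active for $y$, and let $\Sigma_X\subset\Sigma^\alpha$ be the part of $\Sigma\cap\Omega$ over the base of $X$. On $(X-x')\cup\Sigma_X$, the function $H$ varies by $O(\beta/N)$ and $u$ varies by $O(h)$, where $h=(\alpha/\eta+\beta)/N$.
\item If $X$ is active for $y$, then $|\rho(x,y)|\lc1/T$ for \emph{every} $x\in X$.
\end{enumerate}
Near the origin, $\Sigma$ is a graph of small slope over $e^\perp$, with $|a_e|\lc\alpha(\alpha+\beta)$ for $|\bar a|\le\alpha$. Thus
\begin{equation}\label{e:area}
|\Sigma_X|\approx\alpha^nN^{-n}\eta^{-1}.
\end{equation}

Let $J_X$ be the set of relevant $y$ for which $X$ is active. By (c) and \eqref{e:four}, $X\times J_X$ is $(T/C)$-flat. On the other hand, cut the $t$-interval of $X$ into $O(1/\eta)$ intervals of length at most $\alpha/N$. By the first inequality in \eqref{e:du}, each resulting part of $X$ has diameter $O(\alpha/N)$. So $X$ is covered by $O(1/\eta)$ dyadic cubes of side $\alpha/N=(T\beta)^{-1}$. These two facts and Lemma \ref{l:growth} give
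\begin{equation}\label{e:cell}
\|A_{X,J_X}\|^2\lc\mathfrak n:=\min\{\mm_T(A),\eta^{-1}\mq_T(A)\}.
\end{equation}

Symmetrically, a column $y$ and a dyadic cube $I$ of side $\alpha$ determine cells $Y$ of columns $y'$. The corresponding objects are denoted by $e'$, $t'$, $h'=(\beta/\eta+\alpha)/N$ and $\Sigma_Y\subset\Sigma^\beta$.

\medskip\noindent\emph{Step 2. Separation of variables.}
Fix a pair $(x',y)$ in the class, with $x'\in I$ and $y\in J$. Define maps into $\R^d\times\R$ and a bilinear form on that space by
\begin{gather*}
F(a)=\frac{(a,\alpha)}{t(a)},\qquad G(b)=\frac{(b,\beta)}{t'(b)},\\
\Lambda\big((z,z_0),(z',z_0')\big)=N\Big(2z\cdot z'-\frac c\mu z_0z_0'\Big).
\end{gather*}
Then
\begin{equation}\label{e:lift}
T(2a\cdot b-c)=\frac{t(a)t'(b)}\mu\,\Lambda(F(a),G(b)).
\end{equation}
Let $e_1,\dots,e_n$ be an orthonormal basis of $e^\perp$, chosen in terms of $e$ alone. Let $E_1,\dots,E_{d+1}$ be the vectors
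\[
(e_1/N,0),\ \dots,\ (e_n/N,0),\quad(he,0),\quad(0,(N\eta)^{-1}),
\]
and define $E_1',\dots,E'_{d+1}$ symmetrically. For $a^*\in\Sigma_X$ and $b^*\in\Sigma_Y$ we have
\begin{equation}\label{e:bounded}
|\Lambda(E_i,G(b^*))|+|\Lambda(F(a^*),E_j')|+|\Lambda(E_i,E_j')|\lc1 .
\end{equation}
This follows from $|c|\le\eta\mu$, from \eqref{e:b} and its counterpart, from $h,h'\lc1$, and from
\begin{align*}
Nh(\beta+\alpha\eta)&=\frac\mu\eta+\alpha^2+\beta^2+\mu\eta\lc1,\\
Nhh'&=\frac{\mu/\eta+\alpha^2+\beta^2}{N\eta}+\frac\mu N\lc1 .
\end{align*}

Choose once and for all a row $x_X$ in each cell $X$. If $X$ is active, then for $x\in X$ and $a^*\in\Sigma_X$ write
\begin{align*}
F(x-x')-F(x_X-x')&=\sum_if_i(x)E_i,\\
F(a^*)-F(x_X-x')&=\sum_if_i^*(a^*)E_i .
\end{align*}
Since $F(a)=(\omega+ue,\alpha/t)$, property (b) shows that all these coefficients are bounded. Note that $f_i(x)$ and $t(x-x')$ depend on $y$ only through $J$. Define $g_j(y')$ and $g_j^*(b^*)$ symmetrically.

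Let $X,Y$ be active, and let $x\in X$, $y'\in Y$, $a^*\in\Sigma_X$, $b^*\in\Sigma_Y$. Put $z=T(2a^*\cdot b^*-c)$. By \eqref{e:phase} and \eqref{e:lift},
\begin{equation}\label{e:affine}
T\rho(x,y')=\frac{t(a)t'(b)}{t(a^*)t'(b^*)}\,z+\frac{t(a)t'(b)}\mu\,\Xi+\rho_1+\rho_2,
\end{equation}
where
\begin{align*}
\Xi={}&\sum_i(f_i-f_i^*)\Lambda(E_i,G(b^*))+\sum_j(g_j-g_j^*)\Lambda(F(a^*),E_j')\\
&+\sum_{i,j}(f_i-f_i^*)(g_j-g_j^*)\Lambda(E_i,E_j').
\end{align*}
Collect in a vector $\mathbf w$ the following real numbers:
\begin{itemize}
\item the logarithms of $t(a)/\alpha$, $t(a^*)/\alpha$, $t'(b)/\beta$ and $t'(b^*)/\beta$;
\item the coefficients $f_i,f_i^*,g_j,g_j^*$;
\item the values of $\Lambda$ in \eqref{e:bounded};
\item the numbers $\rho_1$ and $\rho_2$.
\end{itemize}
In the nonzero terms of $\cS_\eta$, the vector $\mathbf w$ stays in a fixed box. The right side of \eqref{e:affine} is $\Phi_1(\mathbf w)z+\Phi_2(\mathbf w)$, with fixed smooth functions $\Phi_1>0$ and $\Phi_2$. Moreover,
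\[
k(\Phi_1z+\Phi_2)=\int\Phi_1^{-1}\chi(\zeta/\Phi_1)e^{i\zeta\Phi_2/\Phi_1}e^{i\zeta z}\,d\zeta .
\]
Insert a cutoff in $\mathbf w$ and expand the amplitude in a Fourier series in $\mathbf w$. Each exponential factors over the coordinates of $\mathbf w$, and so
\begin{multline}\label{e:sep}
k(T\rho(x,y'))=\sum_\nu k_\nu\big(T(2a^*\cdot b^*-c)\big)\,\phi_\nu(x)\phi_\nu'(y')\\
\times\psi_\nu(X,a^*)\psi_\nu'(Y,b^*)\,e^{i\zeta_\nu\rho_1}e^{-i\zeta_\nu'\rho_2}.
\end{multline}
Here $\nu$ runs over a lattice and $|\zeta_\nu|+|\zeta_\nu'|\lc|\nu|$. The $k_\nu$ are admissible and independent of $(x',y)$, and the $C^M$ norms of their amplitudes decrease rapidly in $\nu$. The remaining factors are unimodular and may depend on $(x',y)$. However, $\phi_\nu$ depends on $y$ only through $J$, and $\phi_\nu'$ depends on $x'$ only through $I$.

\medskip\noindent\emph{Step 3. Summation.}
Average \eqref{e:sep} over $a^*\in\Sigma_X$ and $b^*\in\Sigma_Y$, and insert the result in $\cS_\eta$. It suffices to treat one $\nu$, allowing polynomial growth in $\nu$, which we suppress from the notation. Put $A_1=e^{i\zeta_\nu T\rho}\circ A$, $A_2=e^{i\zeta'_\nu T\rho}\circ A$ and
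\begin{align*}
\xi_X&=\sum_{x\in X}\phi_\nu(x)P(x',x)A_1(x,y),\\
\xi_Y'&=\sum_{y'\in Y}\phi'_\nu(y')Q(y,y')\overline{A_2(x',y')} .
\end{align*}
The contribution of the pair $(x',y)$ is the bilinear form of the operator in Proposition \ref{p:radon}, with $k_\nu$ in place of $k$, evaluated at the functions
\[
\sum_X\frac{\xi_X\psi_\nu(X,\cdot)}{|\Sigma_X|}\chi_{\Sigma_X}\qquad\text{and}\qquad\sum_Y\frac{\xi'_Y\psi'_\nu(Y,\cdot)}{|\Sigma_Y|}\chi_{\Sigma_Y}.
\]
The sums run over active cells, so by (a) the sets in each of them have bounded overlap. By \eqref{e:area}, this contribution is
\[
\lc T^{-n/2}\varkappa_\eta\cdot\mu^{-n/2}N^n\eta\,\Big(\sum_X|\xi_X|^2\Big)^{1/2}\Big(\sum_Y|\xi'_Y|^2\Big)^{1/2}.
\]

Now fix $x'$, $J$ and $X$, and sum over the relevant $y\in J$. Since $\phi_\nu$ is the same for all these $y$, we may use \eqref{e:block}. With \eqref{e:cell} and Lemma \ref{l:schur}, it gives
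\[
\sum_y|\xi_X|^2\lc\mathfrak n\sum_{x\in X}|P(x',x)|^2 .
\]
By Lemma \ref{l:count} with $\varsigma=\beta$ and $L=16$, for given $x'$ a row $x$ is retained for only $O((\beta_0/\beta)^{n-1})$ cubes $J$. Hence
\[
\sum_{x',y}\sum_X|\xi_X|^2\lc\mathfrak n\,(\beta_0/\beta)^{n-1}\|P\|_2^2,
\]
and symmetrically for $\xi'_Y$. The Cauchy--Schwarz inequality in $(x',y)$ yields
\[
|\cS_\eta|\lc N^{n/2}\eta\,\varkappa_\eta\,(\mu_0/\mu)^{\frac{n-1}2}\,\mathfrak n\,\|P\|_2\|Q\|_2 .
\]
Since $N\mu_0/\mu=T\mu_0$, this is \eqref{e:Seta}. \qed

\section{Proof of the estimate for the Radon transform}\label{s:radon}

We use two classical facts. In both, the amplitude $\psi$ is smooth and compactly supported, and the phase is real and smooth. The constants depend only on the support, the stated lower bound and finitely many derivatives.
\begin{enumerate}
\item[(F1)] If $|\partial_\xi\partial_{\xi'}S|\gtrsim1$ on $\operatorname{supp}\psi$, then the kernel $\psi e^{iLS}$ has norm $O(L^{-1/2})$ on $L_2(\R)$. This is H\"ormander's theorem; see \cite[Chapter IX, \S1]{Ste93}.
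\item[(F2)] Let $\Psi(z,z')$ be defined for $z,z'\in\R^n$. Suppose that its rotational curvature
\[
\det\begin{pmatrix}\Psi&\nabla_{z'}\Psi\\ \nabla_z\Psi&\nabla_z\nabla_{z'}\Psi\end{pmatrix}
\]
is bounded away from $0$ on $\{\Psi=0\}$, in a neighborhood of $\operatorname{supp}\psi$. Then for admissible $k$, the kernel $\psi\,k(N\Psi)$ has norm $O(N^{-(n+1)/2})$ on $L_2(\R^n)$. This is the dyadic $L_2$ estimate for generalized Radon transforms; see \cite[Chapter XI, \S3]{Ste93}.
\end{enumerate}

\subsection{Proof of Proposition \ref{p:radon}: Polar coordinates}
Put $\hat v=v/|v|$. Write the points of $\Sigma^\alpha$ and $\Sigma^\beta$ as
\[
a=\alpha r\omega+a_\parallel\hat v,\qquad b=\beta r'\omega'+b_\parallel\hat v,
\]
where $\omega,\omega'$ lie in the unit sphere $S^{n-1}$ of $v^\perp$ and $r,r'\in[\frac18,2]$. Here
\[
a_\parallel=\sqrt{1-\alpha^2r^2}-\sqrt{1+c},\qquad b_\parallel=\sqrt{1-\beta^2r'^2}-\sqrt{1+c}.
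\]
Then
\[
T(2a\cdot b-c)=2Nrr'\big(\omega\cdot\omega'-g(r,r')\big),\qquad g=\frac{c-2a_\parallel b_\parallel}{2\mu rr'} .
\]
Set $\kappa=|c|/\mu+\mu\le17$. Expanding the square roots gives
\begin{equation}\label{e:g}
g(r,r')=\frac c{2\mu rr'}-\frac{\mu rr'}4+O(\kappa\ell_0^2)
\end{equation}
on $[\frac1{16},4]^2$, and the error bound holds for all derivatives as well.

The change of variables contributes a factor $\approx\mu^{n/2}$ to the norm, and $N\kappa=T|c|+N\mu$. So it suffices to prove the following for the kernel $k(2Nrr'(\omega\cdot\omega'-g))$, with smooth cutoffs in $r$ and $r'$. Its norm on $L_2(dr\,d\omega)$ is
\begin{equation}\label{e:goal}
\lc N^{-n/2}(1+N\kappa)^{-1/3},
\end{equation}
and the exponent $-\frac13$ improves to $-\frac12$ when $|c|\ge C_1\mu^2$.

Fix a small constant $\kappa_0$; the number $\ell_0$ is taken much smaller. Suppose first that $\kappa\ge\kappa_0$. In the variables $z=r\omega$, $z'=r'\omega'$, the kernel is $k(2N\Psi)$ with
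\[
\Psi=z\cdot z'-\frac c{2\mu}+O(\ell_0^2).
\]
On $\{\Psi=0\}$ its rotational curvature is $-c/(2\mu)+O(\ell_0^2)$, which is bounded away from $0$. Thus (F2) gives both assertions. From now on $\kappa<\kappa_0$, so that $|g|\le\frac14$.

\subsection{Estimate in the angular variables}
As in \eqref{e:sep}, a Fourier series in $(\log r,\log r')$ removes the factor $2rr'$ from the argument of $k$. We may therefore consider the kernel $k(N(\omega\cdot\omega'-g))$. By the Funk--Hecke formula, it acts on spherical harmonics of degree $j$ through the radial kernel $\lambda_j(g(r,r'))$, where
\[
\lambda_j(z)=c_n\int_0^\pi k\big(N(\cos\vartheta-z)\big)P_j(\cos\vartheta)\sin^{n-2}\vartheta\,d\vartheta .
\]
Here $P_j$ is the zonal polynomial with $P_j(1)=1$, so $|P_j(\cos\vartheta)|\le1$. We need bounds for these radial operators that are uniform in $j$.

For $n=2$ we have $P_j(\cos\vartheta)=\cos j\vartheta$. For $n\ge3$, Stieltjes' formula states that $P_j(\cos\vartheta)$ equals
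\[
c_n'(\sin\vartheta)^{3-n}\operatorname{Im}\Big(e^{i(j+1)\vartheta}\int_0^1s^j\big[(1-s)(1-se^{2i\vartheta})\big]^{\frac{n-4}2}ds\Big).
\]
It follows from Laplace's integral on replacing the segment from $e^{-i\vartheta}$ to $e^{i\vartheta}$ by two radii. In either case, on compact subsets of $(0,\pi)$,
\[
P_j(\cos\vartheta)=\sum_\pm e^{\pm ij\vartheta}p_j^\pm(\vartheta),\qquad|\partial_\vartheta^lp_j^\pm|\le C_l(1+j)^{-\frac{n-2}2}.
\]

Let $|z|\le\frac14$. Up to an error $O(N^{-M})$, we may cut the integral off smoothly to $|\cos\vartheta|\le\frac34$. Writing $k$ as a Fourier integral produces the phases $N\zeta\cos\vartheta\pm j\vartheta$ with $|\zeta|\approx1$. Integration by parts then gives $\lambda_j=O(N^{-M})$ unless $j\approx N$. For $j\approx N$, substitute $\vartheta=\arccos z+s/N$ and use the rapid decay of $k$ and its derivatives. We obtain
\[
\lambda_j(z)=N^{-n/2}\sum_\pm e^{\pm ij\arccos z}\,w_\pm(z)+O(N^{-M}),
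\]
where $w_\pm$ and all their derivatives are bounded uniformly in $j$ and $N$.

Put $L=j\kappa\approx N\kappa$ and $S=\kappa^{-1}\arcsin g$. It remains to consider a kernel $\psi e^{\pm iLS}$ in the radial variables, with uniformly smooth $\psi$. We must show that its norm is $O((1+L)^{-1/3})$, and $O((1+L)^{-1/2})$ when $|c|\ge C_1\mu^2$.

\subsection{Estimate in the radial variables}
We may assume that $L$ is large. Put $r=e^\xi$ and $r'=e^{\xi'}$. By \eqref{e:g},
\[
S=S_0(\xi+\xi')+O(\ell_0^2+\kappa_0^2),\qquad S_0(w)=\gamma_1e^{-w}-\gamma_2e^w,
\]
together with derivatives, where $\gamma_1=c/(2\mu\kappa)$ and $\gamma_2=\mu/(4\kappa)>0$. Note that $2|\gamma_1|+4\gamma_2=1$ and $S_0''=S_0$. Let $\Phi=\partial_\xi\partial_{\xi'}S$. If $|c|\ge C_1\mu^2$ with $C_1$ large, then $|\Phi|\gtrsim1$, and (F1) gives the bound $L^{-1/2}$.

In general $S_0-S_0'=2\gamma_1e^{-w}$ and $S_0+S_0'=-2\gamma_2e^w<0$. Hence $|S_0|+|S_0'|\gtrsim1$, and $S_0'$ is negative where $|S_0|$ is small. So there is an absolute constant $c_0>0$ such that
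\[
|\Phi|\le c_0\quad\Longrightarrow\quad\partial_\xi\Phi\le-c_0\ \text{ and }\ \partial_{\xi'}\Phi\le-c_0 .
\]
This is a two-sided fold, for which the bound $L^{-1/3}$ is classical \cite{PaS90,PhS91}. We recall the dyadic argument to make the uniformity clear.

For $\varsigma\le c_0$, the set $\{|\Phi|\le\varsigma\}$ meets each horizontal or vertical line in an interval of length $O(\varsigma)$. Decompose the amplitude smoothly into three kinds of pieces: one where $|\Phi|\gtrsim1$; pieces where $|\Phi|\approx\varsigma$, for small dyadic $\varsigma>L^{-1/3}$; and one where $|\Phi|\lc\varsigma=L^{-1/3}$. The first is handled by (F1). Subdivide each of the others smoothly into squares of side $\approx\varsigma$. Each row and each column of squares contains only $O(1)$ of them, so it suffices to estimate a single square.

On a square where $|\Phi|\approx\varsigma$, rescale to unit size and discard the parts of the phase that depend on one variable only. The phase becomes $L\varsigma^3\widetilde S$, where $\widetilde S$ has bounded derivatives and mixed derivative of size $\approx1$. By (F1), the norm is
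\[
\lc\varsigma(L\varsigma^3)^{-1/2}=(L\varsigma)^{-1/2}.
\]
On the squares of the last piece, the Schur test gives $O(L^{-1/3})$. Summing over $\varsigma$ yields $O(L^{-1/3})$. This proves \eqref{e:goal} and Proposition \ref{p:radon}. \qed

\begin{remark}
If the factor $(1+T\mu_0^5)^{1/6}$ were absent from Proposition \ref{p:form}, Lemma \ref{l:step}(i) alone would give Theorem \ref{t:main} for $1<p<\frac{2(d+2)}{d+4}$. That factor comes from the fold. The two-step argument of Section \ref{s:single} reduces its effect to the difference between $d+2$ and $d+\frac{19}{10}$, and we do not know how to remove it entirely.
\end{remark}

\end{document}
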